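\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\mdim}{\mathrm{mdim}}
\newcommand{\widim}{\mathrm{Widim}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\Bx}{\mathrm{Box}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}

\begin{document}

\title[Embedding group actions into Hilbert cubes]{Embedding actions of non-commutative groups into Hilbert cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask when an action of a countable group $\Gamma$ embeds into the shift on $([0,1]^N)^\Gamma$.
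Gutman and Tsukamoto found the optimal condition for minimal $\Z$-actions, and Shi extended it to all $\Z$-actions by means of Meyerovitch's dynamical dimension.
We prove that dynamical dimension less than $N/2$ suffices for every action of a group of subexponential growth, and for every action of a virtually metanilpotent group.
All countable amenable linear groups are covered.
Freeness, markers and comparison are not assumed, and the embeddings are generic.
For free minimal actions of infinite virtually polycyclic groups we show that mean dimension less than $N/2$ suffices.
The generic embedding theorem fails for every non-amenable group.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Embedding into Hilbert cubes}

Let $\Gamma$ be a countable group with identity $e$.
A \textbf{$\Gamma$-system} is a nonempty compact metric space $(X,d)$ on which $\Gamma$ acts by homeomorphisms.
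The \textbf{shift} on $([0,1]^N)^\Gamma$ is given by $(\gamma z)_g=z_{g\gamma}$.
The equivariant continuous maps from $X$ to this shift are exactly the maps
\[ I_f(x)=(f(gx))_{g\in\Gamma},\qquad f\in C(X,[0,1]^N). \]

\begin{problem}
Decide whether $I_f$ is injective for some $f\in C(X,[0,1]^N)$.
\end{problem}

We say that $X$ \textbf{embeds generically} into $([0,1]^N)^\Gamma$ if such $f$ form a dense $G_\delta$ set in the uniform topology.

Consider first $\Gamma=\Z$.
Lindenstrauss--Weiss \cite{LW} showed that the mean dimension $\mdim$ is an obstruction to embedding.
Lindenstrauss \cite{Lin} embedded the minimal systems with $\mdim<N/36$, and the sharp bound is due to Gutman--Tsukamoto \cite{GT}.

\begin{theorem}[Gutman--Tsukamoto]\label{thm:GT}
A minimal $\Z$-system with $\mdim(X,\Z)<N/2$ embeds into $([0,1]^N)^\Z$.
\end{theorem}

They asked for two extensions: to general systems, and to non-commutative groups.

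For general systems mean dimension is not the right invariant.
Dranishnikov--Levin \cite{DL} found a free $\Z$-system of mean dimension zero which embeds into none of these shifts.
Meyerovitch \cite{Mey} then introduced the \textbf{dynamical dimension} $\dim(X,\Gamma)$, reviewed in Section \ref{sec:basic}.
He proved that if $\dim(X,\Gamma)<N/2$, then a generic $I_f$ is an isomorphism for every invariant measure, and is injective when $X$ is distal.
Shi \cite{Shi} obtained injectivity for all $\Z$-systems.

\begin{theorem}[Shi, 2026]
A $\Z$-system with $\dim(X,\Z)<N/2$ embeds generically into $([0,1]^N)^\Z$.
\end{theorem}

For other groups, the known sharp results need further hypotheses on the action.
Gutman--Qiao--Tsukamoto \cite{GQT} treated $\Z^k$-systems with the marker property.
Naryshkin \cite{Nar24} treated free actions of amenable groups having both the uniform Rokhlin property and dynamical comparison, and Gutman--Liu \cite{GuL} proved genericity in that setting.
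Finite dimensional spaces were handled by Gutman--Levin--Meyerovitch \cite{GLM}.
To our knowledge, general actions had not been treated even for $\Z^2$.

We carry out both extensions at once for a large class of groups.
A group is \textbf{metanilpotent} if it has a nilpotent normal subgroup with nilpotent quotient.
Call a countable group \textbf{admissible} if each of its finitely generated subgroups either has subexponential growth or is virtually metanilpotent.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $\Gamma$ be an admissible group. Every $\Gamma$-system with
\[ \dim(X,\Gamma)<\frac N2 \]
embeds generically into $([0,1]^N)^\Gamma$.
\end{theorem}

Admissible groups are amenable.
They include the nilpotent groups, the locally finite groups and the groups of intermediate growth.
They also include many groups of exponential growth: all metabelian groups, such as $(\Z/2\Z)\wr\Z^k$, $\Z\wr\Z$ and $BS(1,n)$, all virtually polycyclic groups, and all countable amenable linear groups.
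Indeed, by the theorems of Tits and Mal'cev \cite{Seg,Tit}, finitely generated groups of the last two kinds are virtually nilpotent-by-abelian.

The constant $1/2$ cannot be improved for any $\Gamma$.
Take the trivial action on a $k$-dimensional complex which does not embed into $\R^{2k}$.
It has dynamical dimension $k$ and does not embed into $([0,1]^{2k})^\Gamma$.
Minimal examples for $\Z$ are in \cite{LT}.

Dynamical dimension is monotone under embeddings and equals $N$ for $([0,1]^N)^\Gamma$ \cite[Proposition 3.1, Theorem 8.1]{Mey}. Hence:

\begin{corollary}
An action of an admissible group $\Gamma$ embeds into $([0,1]^N)^\Gamma$ for some $N$ if and only if its dynamical dimension is finite.
\end{corollary}

\subsection{Minimal systems and mean dimension}

For free actions with the uniform Rokhlin property, the two dimensions agree \cite{Mey}.
So for admissible groups, Theorem \ref{thm:main} removes the comparison hypothesis from \cite{Nar24,GuL}.
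Naryshkin \cite{Nar24} asked whether the marker property implies the uniform Rokhlin property (in an equivalent form) when the group has an infinite conjugacy class.
We answer this for polycyclic groups.

\begin{theorem}\label{thm:URP}
Let $\Gamma$ be an infinite virtually polycyclic group.
Every $\Gamma$-system with the marker property has the uniform Rokhlin property.
\end{theorem}

Free minimal systems and their extensions are free and have the marker property.
So Theorems \ref{thm:main} and \ref{thm:URP} give the non-commutative version of Theorem \ref{thm:GT}.

\begin{corollary}\label{cor:minimal}
Let $\Gamma$ be an infinite virtually polycyclic group, and let $X$ be a free minimal $\Gamma$-system or an extension of one.
If $\mdim(X,\Gamma)<N/2$, then $X$ embeds generically into $([0,1]^N)^\Gamma$.
\end{corollary}

When $\Gamma$ is virtually nilpotent, this also follows from Theorem \ref{thm:URP} together with \cite{Nar22,Nar24,GuL}.

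Some hypothesis on the group is needed in Theorem \ref{thm:main}.

\begin{theorem}\label{thm:nonamenable}
For every non-amenable countable group $\Gamma$ and every $N$, there is a $\Gamma$-system with $\dim(X,\Gamma)=0$ which does not embed generically into $([0,1]^N)^\Gamma$.
\end{theorem}

\subsection{Open problems}

Our results stop short of the following statements.
\begin{itemize}
\item \textit{Does Theorem \ref{thm:main} hold for all amenable groups?}
By Theorem \ref{thm:nonamenable} this is the largest possible class.
We do not know the answer for $\Z\wr(\Z\wr\Z)$.
Glasner--Liu \cite{GlL} proved comparison for all amenable groups acting on zero dimensional spaces, but we have not been able to transfer this to the embedding problem.
\item \textit{Does Corollary \ref{cor:minimal} hold for all infinite admissible groups?}
Our proof of Theorem \ref{thm:URP} uses that all subgroups are finitely generated.
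\item \textit{For a non-amenable group, does $\dim(X,\Gamma)<N/2$ give at least one embedding?}
Theorem \ref{thm:nonamenable} only rules out density.
\end{itemize}

\section{Basic materials}\label{sec:basic}

\subsection{Review of dimensions and towers}

For a subgroup $H\subset\Gamma$, let $\M(H)$ be the compact set of $H$-invariant Borel probability measures on the system under discussion.
For a finite open cover $\mathcal V$ of $X$, put $\ord(\mathcal V,x)=\#\{O\in\mathcal V\mid x\in O\}-1$. Then
\[ \dim(X,\Gamma)=\sup_{\mathcal U}\ \inf_{\mathcal V}\ \sup_{\mu\in\M(\Gamma)}\int\ord(\mathcal V,x)\,d\mu(x), \]
where $\mathcal U$ runs over the finite open covers and $\mathcal V$ over their finite open refinements.

Let $\Gamma$ be infinite and amenable, with a F{\o}lner sequence $(F_n)$. Then
\[ \mdim(X,\Gamma)=\lim_{\varepsilon\to0}\lim_{n\to\infty}\frac{\widim_\varepsilon(X,d_{F_n})}{|F_n|},\qquad d_{F}(x,y)=\max_{g\in F}d(gx,gy). \]
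Here $\widim_\varepsilon$ is the least dimension of a finite complex receiving a continuous map whose fibers have diameter less than $\varepsilon$.

A system has the \textbf{marker property} if for every finite $L\subset\Gamma\setminus\{e\}$ there is an open set $U$ with $\Gamma U=X$ and $U\cap aU=\emptyset$ for all $a\in L$.
A \textbf{castle} consists of finitely many finite \textit{shapes} $S_i\subset\Gamma$ and open \textit{bases} $O_i\subset X$ such that the \textit{levels} $sO_i$ $(s\in S_i)$ are pairwise disjoint.
A system has the \textbf{uniform Rokhlin property} if for every finite $K\subset\Gamma$ and $\varepsilon>0$ there is a castle with
\begin{equation}\label{eq:URP}
|KS_i\setminus S_i|<\varepsilon|S_i|\quad(\forall i),\qquad \mu\Bigl(\bigcup_iS_iO_i\Bigr)>1-\varepsilon\quad(\forall\mu\in\M(\Gamma)).
\end{equation}
We quote two results on infinite amenable groups. They are not used for Theorem \ref{thm:main}.
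\begin{itemize}
\item A free system with the uniform Rokhlin property satisfies $\dim(X,\Gamma)=\mdim(X,\Gamma)$ \cite[Theorem 9.2]{Mey}.
\item A free zero dimensional system has the uniform Rokhlin property \cite[Section 3]{KS}. By compactness of $\M(\Gamma)$, the bases can be taken clopen.
\end{itemize}

\subsection{Coding by a simplex}

For a finite set $V$, let $\Delta\subset\R^V$ be the simplex of probability vectors.
For $p\in\Delta$ put $\kappa(p)=|\supp\,p|-1$. This is the dimension of the smallest face containing $p$.
The next lemma is Shi's coding \cite[Section 3]{Shi}, with F{\o}lner sets in place of intervals.

\begin{lemma}\label{lem:coding}
Let $\Gamma$ be amenable, $\dim(X,\Gamma)<\rho$, $f_0\in C(X,(0,1)^N)$ and $\varepsilon>0$.
There are a finite set $V$, a continuous map $\pi:X\to\Delta$, a linear map $A:\R^V\to\R^N$ and a finite set $F\subset\Gamma$ containing $e$ such that:
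\begin{enumerate}
\item $A(\Delta)\subset(0,1)^N$ and $\|A\circ\pi-f_0\|_\infty<\varepsilon$;
\item if $\supp\,\pi(x)\cap\supp\,\pi(y)\ne\emptyset$, then $d(x,y)<\varepsilon$;
\item $\sum_{a\in F}\kappa(\pi(ax))\le\rho|F|$ for all $x\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a finite cover $\mathcal V=\{O_v\}_{v\in V}$ by nonempty open sets such that all $O_v$ and $f_0(O_v)$ have diameter less than $\varepsilon$, and $\int\ord(\mathcal V,x)\,d\mu<\rho$ for all $\mu\in\M(\Gamma)$.
Let $\pi=(\pi_v)$ be a partition of unity whose closed supports $C_v$ lie in $O_v$.
Let $A$ send the vertex $v$ to a point of $f_0(O_v)$. Then (1) and (2) hold.

The function $k=\sum_v1_{C_v}-1$ is upper semicontinuous, and $\kappa\circ\pi\le k\le\ord(\mathcal V,\cdot)$.
Suppose (3) failed for every member $F_n$ of a F{\o}lner sequence, at points $x_n$.
A limit of the measures $|F_n|^{-1}\sum_{a\in F_n}\delta_{ax_n}$ would be an invariant measure with $\int k\,d\mu\ge\rho$, which is impossible.
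So (3) holds for some $F$. A right translation puts $e$ in $F$.
\end{proof}

\section{Technical main theorem and the proof of Theorem \ref{thm:main}}

\subsection{Technical main theorem}

Let $\Gamma$ be generated by a finite set $F\ni e$. Fix $V$ and $0<\rho<N/2$, and put
\[ Z=\Bigl\{z\in\Delta^\Gamma\ \Big|\ \sum_{a\in F}\kappa(z_{ag})\le\rho|F|\ \text{ for all }g\in\Gamma\Bigr\}. \]

\begin{theorem}\label{thm:tech}
Suppose that $\Gamma$ has subexponential growth or is virtually metanilpotent.
For every linear map $A:\R^V\to\R^N$ and $\delta>0$, there are a finite set $\Lambda\subset\Gamma$ containing $e$ and continuous maps $\varphi_a:\Delta\to\R^N$ $(a\in\Lambda)$ with
\[ \|\varphi_e-A|_\Delta\|_\infty+\sum_{a\ne e}\|\varphi_a\|_\infty<\delta \]
and the following property. If $z,z'\in Z$ satisfy
\begin{equation}\label{eq:same}
\sum_{a\in\Lambda}\varphi_a(z_{ag})=\sum_{a\in\Lambda}\varphi_a(z'_{ag})\qquad(\forall g\in\Gamma),
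\end{equation}
then $\supp\,z_e\cap\supp\,z'_e\ne\emptyset$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:tech}]
Let $\mathcal G_\varepsilon$ be the set of $f\in C(X,[0,1]^N)$ such that $I_f(x)=I_f(y)$ implies $d(x,y)<\varepsilon$.
It is open by compactness, and $\bigcap_n\mathcal G_{1/n}$ is the set of $f$ with $I_f$ injective.
By the Baire theorem it is enough to find, for every $f_0\in C(X,(0,1)^N)$ and $\varepsilon>0$, an $f\in\mathcal G_\varepsilon$ within $2\varepsilon$ of $f_0$.

Apply Lemma \ref{lem:coding} with $\dim(X,\Gamma)<\rho<N/2$.
Then apply Theorem \ref{thm:tech} to the subgroup $\Gamma_0$ generated by $F$, and put
\[ f(x)=\sum_{a\in\Lambda}\varphi_a(\pi(ax)). \]
For small $\delta$, this map takes values in $[0,1]^N$ and is within $2\varepsilon$ of $f_0$.
If $I_f(x)=I_f(y)$, then $(\pi(gx))_{g\in\Gamma_0}$ and $(\pi(gy))_{g\in\Gamma_0}$ lie in $Z$ and satisfy \eqref{eq:same}.
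So $d(x,y)<\varepsilon$ by Lemma \ref{lem:coding} (2).
\end{proof}

\subsection{Ideas of the proof}

The system \eqref{eq:same} has $N$ equations per site and, on average, at most $2\rho<N$ unknowns per site.
On $\Z$, Shi finds an interval in which the equations determine all the unknowns.
This uses that an interval has only two boundary points.
In other groups a F{\o}lner set has a large boundary, and $z,z'$ may differ on a thin set concentrated near it.
We overcome this in two ways.

\begin{itemize}
\item \textbf{Subexponential growth} (Section \ref{sec:subexp}).
We take generic \textit{nonlinear} maps $\varphi_a$.
A finite set of equations then involves at least as many unknowns as its rank.
Testing this on a Poisson random set, we show that the set where $z\ne z'$ must grow exponentially.
Expansion was played against growth in a similar way by Downarowicz--Zhang \cite{DZ} to prove comparison.

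\item \textbf{Metanilpotent groups} (Sections \ref{sec:greedy} and \ref{sec:linear}).
We take \textit{linear} maps of very different sizes.
Gaussian elimination then follows a greedy algorithm which assigns unknowns to equations.
We prove that the algorithm stops by descending a normal series.
On each abelian factor, one round squares the density of the remaining unknowns.
Greedy matching was used for groups of polynomial growth in \cite{Nar22}, and induction along normal series for Borel asymptotic dimension in \cite{CJMST}.
\end{itemize}

\section{Groups of subexponential growth}\label{sec:subexp}

Here we prove Theorem \ref{thm:tech} when $\Gamma$ has subexponential growth, with $\Lambda=F$.
As in \cite[Section 4]{GT}, general position comes from the dimension theory of semi-algebraic sets \cite[Section 2.8]{BCR}.

\begin{lemma}\label{lem:generic}
A dense set of $(\varphi_a)\in C(\Delta,\R^N)^F$ has the following property.
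Let $p_1,\dots,p_n\in\Delta$ be distinct, and let $\xi^1,\dots,\xi^R\in\Z^{F\times\{1,\dots,n\}}$ be linearly independent. If
\begin{equation}\label{eq:relations}
\sum_{a,i}\xi^j_{a,i}\,\varphi_a(p_i)=0\qquad(1\le j\le R),
\end{equation}
then $NR\le\sum_i\kappa(p_i)$.
\end{lemma}

\begin{proof}
Fix $n$, independent vectors $\xi^1,\dots,\xi^R$, faces $\Delta_1,\dots,\Delta_n$ with $\sum\dim\Delta_i<NR$, and an integer $k\ge1$.
Consider the set of $\varphi$ for which \eqref{eq:relations} holds at some points $p_i\in\Delta_i$ with mutual distances at least $1/k$.
This set is closed, and there are countably many choices of the data.
So it suffices to show that its complement is dense.

Let $\mathcal P$ be the space of $F$-tuples of polynomial maps of degree at most $m$, where $m\ge n$.
Arbitrary values at $n$ distinct points can be interpolated in $\mathcal P$.
So for fixed distinct $p_i$, the equations \eqref{eq:relations} define a subspace of codimension $NR$ in $\mathcal P$.
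Hence the semi-algebraic set of solutions $(\varphi,p_1,\dots,p_n)$ has dimension less than $\dim\mathcal P$, and its projection to $\mathcal P$ is nowhere dense.
Since $m$ is arbitrary, the Weierstrass theorem finishes the proof.
\end{proof}

Choose $\varphi$ as in the lemma, close to the tuple with $\varphi_e=A$ and $\varphi_a=0$ for $a\ne e$.
Let $z,z'\in Z$ satisfy \eqref{eq:same}. We assume $z\ne z'$ and derive a contradiction.

Choose $c>0$ and $\theta>1$ such that
\[ \beta:=2\rho+2c,\qquad \lambda:=\frac{N}{\beta\theta^2}>1. \]
Let $|g|$ be the word length for $F\cup F^{-1}$.
Put $w(g)=\theta^{-|g|}$ and $w(E)=\sum_{g\in E}w(g)$. Then
\begin{equation}\label{eq:weight}
\theta^{-1}\le\frac{w(a^{\pm1}g)}{w(g)}\le\theta\quad(a\in F),\qquad \sum_gw(g)^b<\infty\quad(\forall b>0).
\end{equation}
The summability is the only use of subexponential growth.

Let $P(g)=\{z_g,z'_g\}$ if $z_g\ne z'_g$, and $P(g)=\emptyset$ otherwise.
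For $p\in\Delta$ put $G_p=\{g\mid p\in P(g)\}$ and $m_p=w(G_p)$. Define
\[ U(t)=\sum_p(\kappa(p)+c)\bigl(1-e^{-tm_p}\bigr)\qquad(t\ge0). \]
Since $z\ne z'$, we have $U(1)>0$.
For $0<b\le1$ we have $1-e^{-tm_p}\le t^bm_p^b\le t^b\sum_{g\in G_p}w(g)^b$, and each $g$ lies in at most two sets $G_p$. So
\begin{equation}\label{eq:slow}
U(t)=O(t^b)\qquad\text{for every }0<b\le1.
\end{equation}

\begin{lemma}\label{lem:fast}
$U(\theta|F|t)\ge\lambda U(t)$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Define finitely supported integer vectors $\xi(g)$, indexed by $F\times\Delta$, by
\[ \xi(g)_{a,p}=1_{\{z_{ag}=p\}}-1_{\{z'_{ag}=p\}}. \]
This entry is nonzero exactly when $ag\in G_p$.
Equation \eqref{eq:same} says that $\sum_{a,p}\xi(g)_{a,p}\varphi_a(p)=0$.

Let each $g\in\Gamma$ arrive at an independent exponential time of rate $w(g)$.
Let $J_t$ be the set of elements which have arrived by time $t$. It is almost surely finite, and
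\[ \mathbb P(J_t\cap E=\emptyset)=e^{-tw(E)}\qquad(E\subset\Gamma). \]
Let $R(t)$ be the expected rank of $\{\xi(g)\mid g\in J_t\}$. We estimate it from both sides.

\textbf{Upper bound.}
The vectors $\xi(g)$ with $g\in J_t$ involve only those $p$ for which $J_t$ meets $F^{-1}G_p$.
Also $w(F^{-1}G_p)\le\theta|F|m_p$. Lemma \ref{lem:generic} gives
\begin{equation}\label{eq:upper}
NR(t)\le\sum_p\kappa(p)\bigl(1-e^{-\theta|F|tm_p}\bigr)\le U(\theta|F|t).
\end{equation}

\textbf{Lower bound.}
Put
\[ k(g)=\kappa(z_g)+\kappa(z'_g)+2c,\qquad \ell_t(g)=\max_{p\in P(g)}e^{-tm_p}, \]
where $\ell_t(g)=0$ if $P(g)=\emptyset$.
Since $\sum_pm_p<\infty$, we may differentiate term by term:
\begin{equation}\label{eq:derivative}
U'(t)=\sum_gw(g)\sum_{p\in P(g)}(\kappa(p)+c)e^{-tm_p}\le\sum_gw(g)k(g)\ell_t(g).
\end{equation}
The rank increases by one whenever a vector outside the current span arrives. Hence
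\[ R(t)=\int_0^t\sum_gw(g)\,\mathbb P\bigl(\xi(g)\notin\mathrm{span}\,\xi(J_s)\bigr)\,ds. \]
Let $a\in F$ and $p\in P(ag)$.
If $J_s$ misses $a^{-1}G_p$, then the $(a,p)$-entry is nonzero for $\xi(g)$ and zero for all vectors of $\xi(J_s)$.
This event has probability at least $e^{-\theta sm_p}$.
So the probability in the integral is at least $\max_{a\in F}\ell_{\theta s}(ag)$.

Since $z,z'\in Z$, we have $\sum_{a\in F}k(ag)\le\beta|F|$. Therefore
\[ \beta\max_{a\in F}\ell_{\theta s}(ag)\ge\frac1{|F|}\sum_{a\in F}k(ag)\,\ell_{\theta s}(ag). \]
Multiply by $w(g)\ge\theta^{-1}w(ag)$, sum over $g$, and use \eqref{eq:derivative}. We get
\[ \beta R(t)\ge\theta^{-1}\int_0^tU'(\theta s)\,ds=\theta^{-2}U(\theta t)\ge\theta^{-2}U(t). \]
Together with \eqref{eq:upper}, this proves the lemma.
\end{proof}

Iterating Lemma \ref{lem:fast} gives $U((\theta|F|)^n)\ge\lambda^nU(1)$ for all $n$.
This contradicts \eqref{eq:slow} when $(\theta|F|)^b<\lambda$.
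Hence $z=z'$, and Theorem \ref{thm:tech} holds for groups of subexponential growth.

\section{The greedy algorithm on metanilpotent groups}\label{sec:greedy}

In this section $\Gamma$ is finitely generated and virtually metanilpotent. Consider the subshift
\[ \Omega=\Bigl\{\omega\in\{0,1,\dots,|V|\}^\Gamma\ \Big|\ \sum_{a\in F}\omega_{ag}\le2\rho|F|\ \text{ for all }g\Bigr\}. \]
A \textbf{state} is a pair $(s,r)$ of continuous functions from $\Omega$ to the nonnegative integers.
We think of $s$ as demand and of $r$ as capacity.
The initial state is $s(\omega)=\omega_e$, $r(\omega)=N$.
For $a\in\Gamma$, the \textbf{move} $a$ replaces $(s,r)$ by
\[ (s-m,\ r-m\circ a^{-1}),\qquad\text{where } m=\min(s,r\circ a). \]
Moves decrease both functions.
After the move $a$, we have $\min(s,r\circ a)=0$ at all later times.

\begin{proposition}\label{prop:greedy}
There is a finite sequence of moves $a_0=e,a_1,\dots,a_n$ whose final state satisfies $\max_ir(a_i\omega)>0$ for all $\omega\in\Omega$.
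\end{proposition}

\subsection{Averaging over a normal subgroup}

We write $f(\nu)=\int f\,d\nu$.
If $H$ is normal in $\Gamma$, then $\Gamma/H$ acts on $\M(H)$ and preserves the $H$-ergodic measures.

\begin{lemma}\label{lem:run}
Let $H$ be normal and let $\Lambda\subset\Gamma/H$ be finite.
Starting from a state $(s,r)$, make an infinite sequence of moves whose images lie in $\Lambda$.
Let $(s_j,r_j)$ be the successive states and $(s_\infty,r_\infty)$ their limit. Let $Q\subset\Gamma/H$ be finite.
\begin{enumerate}
\item For $\nu\in\M(H)$,
\[ \sum_{q\in Q}(r-r_\infty)(q\nu)\le\sum_{q\in\Lambda^{-1}Q}s(q\nu). \]
\item Suppose that every element above $\Lambda$ occurs in the sequence.
If $\nu\in\M(H)$ is ergodic and $s_\infty(\nu)>0$, then $r_\infty(a\nu)=0$ for all $a\in\Lambda$.
\item If $\sum_{q\in Q}s_\infty(q\nu)<\sigma$ for all ergodic $\nu\in\M(H)$, then there is $j$ with $\sum_{q\in Q}s_j(q\nu)<\sigma$ for all $\nu\in\M(H)$.
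\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let the $j$-th move $b_j$ transfer the amount $m_j$.
The left side equals $\sum_j\sum_{q\in Q}m_j(b_j^{-1}q\nu)$.
For each $j$, the map $q\mapsto b_j^{-1}q$ injects $Q$ into $\Lambda^{-1}Q$, and $\sum_jm_j\le s$.

(2) Lift $a$ to $\Gamma$. If $s_\infty(\omega)>0$, then $r_\infty(ah\omega)=0$ for all $h\in H$.
By ergodicity, the $H$-translates of $\{s_\infty>0\}$ cover $\nu$-almost all of $\Omega$.

(3) By ergodic decomposition the hypothesis holds on all of $\M(H)$.
The sets of $\nu$ satisfying the inequality for $s_j$ are open, increase with $j$, and cover this compact space.
\end{proof}

When the hypothesis of (2) holds, we say that the sequence \textbf{runs through} $\Lambda$.

Call a normal subgroup $H$ \textbf{good} if there are a finite set $T\subset\Gamma$ and $\delta>0$ with the following property.
For every $\sigma>0$, some finite sequence of moves, beginning with $e$, leads from the initial state to a state with
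\begin{equation}\label{eq:good}
s(\nu)<\sigma,\qquad\sum_{t\in T}r(t\nu)>\delta\qquad(\forall\nu\in\M(H)).
\end{equation}
It is essential that $T$ and $\delta$ do not depend on $\sigma$.

\begin{lemma}\label{lem:top}
Every normal subgroup of finite index is good.
\end{lemma}

\begin{proof}
For $\mu\in\M(\Gamma)$, moves preserve $r(\mu)-s(\mu)$, and this is at least $N-2\rho>0$.
Make all the moves in $\Gamma$, beginning with $e$.
Then $r_\infty(\mu)>0$, so $s_\infty(\mu)=0$ for ergodic $\mu$ by Lemma \ref{lem:run} (2).
By (3), $\Gamma$ is good.
If $H$ has a finite transversal $T$ and $\nu\in\M(H)$, then $|T|^{-1}\sum_{t\in T}t\nu\in\M(\Gamma)$. So $H$ is good too.
\end{proof}

\subsection{Descending an abelian factor}

Let $\mathsf A$ be a countable abelian group, written multiplicatively.
For a nonempty finite $S\subset\mathsf A$ and $n\ge1$, put
\[ \Bx(S,n)=\Bigl\{\prod_{x\in S}x^{k_x}\ \Big|\ |k_x|\le n\Bigr\}. \]
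For finite $Y\subset\mathsf A$ and $x\in\mathsf A$, the function $\ell\mapsto|Y\cup Yx\cup\dots\cup Yx^{\ell-1}|$ has non-increasing increments.
So its quotient by $\ell$ is non-increasing.
Applying this to one generator at a time, we get
\begin{equation}\label{eq:box}
|\Bx(S,n')|\le(n'/n)^{|S|}\,|\Bx(S,n)|\qquad(n'\ge n).
\end{equation}
In particular $\mathsf A$ has a F{\o}lner sequence of boxes.

Suppose $\mathsf A$ acts on a set carrying a function $f\ge0$, and let $B$ be a box.
We write $f\le_B\sigma$ if $\sum_{b\in B}f(b\nu)\le\sigma|B|$ for every point $\nu$, and define $f\ge_B\delta$ in the same way.
Since $B=B^{-1}$, double counting gives, for every finite $Y\subset\mathsf A$,
\begin{equation}\label{eq:count}
\begin{split}
f\le_B\sigma\ &\Longrightarrow\ \sum_{y\in Y}f(y\nu)\le\sigma|YB|,\\
f\ge_B\delta\ &\Longrightarrow\ \sum_{y\in YB}f(y\nu)\ge\delta|Y|.
\end{split}
\end{equation}

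\begin{lemma}\label{lem:descent}
Let $H'\subset H$ be normal subgroups of $\Gamma$ such that $\mathsf A=H/H'$ is abelian.
Suppose that $\Gamma$ acts on $\mathsf A$ by conjugation through a group of polynomial growth.
If $H$ is good, then so is $H'$.
\end{lemma}

\begin{proof}
Take $T$ and $\delta$ for $H$.
We work in $\Gamma/H'$ and regard $s$ and $R=\sum_{t\in T}r\circ t$ as functions on $\M(H')$.
Put
\[ c=\frac{8|T|^2}{\delta},\qquad \sigma_i=\frac{2^{-2^i}}{2c},\qquad\text{so that }\ \sigma_{i+1}=2c\sigma_i^2. \]
Make the moves which give \eqref{eq:good} with $\sigma=\sigma_0$, and call the result \textit{state $0$}.
Limits of averages of measures in $\M(H')$ over F{\o}lner sets of $\mathsf A$ belong to $\M(H)$.
So there is a box $B_0=\Bx(S_0,n_0)$ such that $s\le_{B_0}\sigma_0$ and $R\ge_{B_0}\delta$ in state $0$.

\textbf{Step 1: The scales.}
Define
\[ S_{i+1}=\bigcup_{u\in T^{-1}T}uS_iu^{-1},\qquad n_{i+1}=(12|S_{i+1}|+1)n_i,\qquad B_i=\Bx(S_i,n_i). \]
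The sets $S_i$ and $B_i$ increase with $i$.
Put $C_i=\Bx(S_{i+1},12|S_{i+1}|n_i)$, so that $C_iB_0\subset B_{i+1}$.
By \eqref{eq:box},
\begin{equation}\label{eq:scales}
|B_{i+1}\cdot B_i^2\cdot u^{-1}B_i^3u|\le2|C_i|\le2|B_{i+1}|\qquad(u\in T^{-1}T).
\end{equation}
By the growth hypothesis, $|S_i|$ is bounded by a polynomial in $i$.
Hence so are $\log n_i$ and $\log|B_i|\le|S_i|\log(2n_i+1)$. It follows that
\begin{equation}\label{eq:win}
\sigma_i|B_{i+1}|\to0\qquad(i\to\infty).
\end{equation}

\textbf{Step 2: Loss of capacity.}
Let $j\le i$. Start from a state with $s\le_{B_j}\sigma_j$ and make any sequence of moves above $TB_i^2$. We claim that
\begin{equation}\label{eq:loss}
\sum_{x\in B_{i+1}B_i^2}(R-R_\infty)(x\nu)\le2|T|^2\sigma_j|B_{i+1}|\qquad(\nu\in\M(H')).
\end{equation}
For $t\in T$, apply Lemma \ref{lem:run} (1) with $Q=tB_{i+1}B_i^2$ and $\Lambda=TB_i^2$.
The set $\Lambda^{-1}Q$ is the union, over $t'\in T$, of the sets $Y_uu$, where
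\[ u=t'^{-1}t,\qquad Y_u=B_i^2\cdot uB_{i+1}B_i^2u^{-1}\subset\mathsf A. \]
By \eqref{eq:count} and \eqref{eq:scales}, $\sum_{y\in Y_u}s(yu\nu)\le\sigma_j|Y_uB_j|\le2\sigma_j|B_{i+1}|$.
Summing over $t$ and $t'$ proves the claim.

\textbf{Step 3: Squaring the density.}
We construct \textit{state $i$}, reached from state $0$ by finitely many moves above $TB_i^2$, such that
\begin{equation}\label{eq:state}
s\le_{B_i}\sigma_i,\qquad R\ge_{B_i}\delta/4.
\end{equation}
State $0$ qualifies. Given state $i$, denoted $(s,r)$, run through $TB_i^2$.

We first estimate the capacity.
In state $0$, \eqref{eq:count} and \eqref{eq:scales} give
\[ \sum_{x\in B_{i+1}}R(x\nu)\ge\delta|C_i|\ge\delta|B_{i+1}|/2. \]
Apply \eqref{eq:loss} with $j=0$ to all the moves made since state $0$.
As $2|T|^2\sigma_0=\delta/16$, we obtain
\begin{equation}\label{eq:capacity}
R_\infty\ge_{B_{i+1}}\delta/4.
\end{equation}

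Next we estimate the demand. Let $\nu\in\M(H')$ be ergodic, and put
\[ Y=\{x\in B_{i+1}\mid s_\infty(x\nu)>0\}. \]
By Lemma \ref{lem:run} (2), $R_\infty(x\nu)=0$ for $x\in YB_i^2$.
In state $i$, the sum of $R(x\nu)$ over $YB_i^2$ was at least $\delta|YB_i|/4$, by \eqref{eq:count}.
So \eqref{eq:loss} with $j=i$ gives
\begin{equation}\label{eq:survivors}
|YB_i|\le c\sigma_i|B_{i+1}|.
\end{equation}
Using \eqref{eq:count} again,
\[ \sum_{x\in B_{i+1}}s_\infty(x\nu)\le\sum_{x\in Y}s(x\nu)\le\sigma_i|YB_i|\le c\sigma_i^2|B_{i+1}|<\sigma_{i+1}|B_{i+1}|. \]
By Lemma \ref{lem:run} (3) and \eqref{eq:capacity}, a finite part of the run leads to state $i+1$.

\textbf{Step 4: Conclusion.}
By \eqref{eq:win}, there is $i$ with $c\sigma_i|B_{i+1}|<1$.
For this $i$, \eqref{eq:survivors} forces $Y=\emptyset$.
So $s_\infty(\nu)=0$ for every ergodic $\nu\in\M(H')$.
By Lemma \ref{lem:run} (3), finite parts of this run make $s$ uniformly as small as we wish on $\M(H')$, and \eqref{eq:capacity} holds throughout.
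Thus $H'$ is good, with a lift of $TB_{i+1}$ in place of $T$ and $\delta/(8|T|)$ in place of $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:greedy}]
Take a metanilpotent normal subgroup $\Gamma_1$ of finite index.
Some term $M$ of its lower central series is nilpotent.
Follow the lower central series of $\Gamma_1$ down to $M$, and then that of $M$ down to $\{e\}$.
All terms are normal in $\Gamma$, all factors are abelian, and $M$ acts trivially on every factor.
The group $\Gamma/M$ is finitely generated and virtually nilpotent, so it has polynomial growth.
By Lemmas \ref{lem:top} and \ref{lem:descent}, the trivial subgroup is good.

Apply \eqref{eq:good} with $\sigma=1$ to point masses.
We reach a state with $s=0$ and $\max_{t\in T}r(t\omega)>0$ for all $\omega$.
Finally append the moves $t\in T$, which no longer change the state.
\end{proof}

\section{From the greedy algorithm to linear maps}\label{sec:linear}

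Here we prove Theorem \ref{thm:tech} for virtually metanilpotent $\Gamma$.
Let $a_0=e,a_1,\dots,a_n$ be given by Proposition \ref{prop:greedy}.

\subsection{Choice of the maps}

For subspaces $L\subset\R^V$, $M\subset\R^N$ and a linear map $B:\R^V\to\R^N$, put
\[ L'=\{u\in L\mid Bu\perp M\},\qquad M'=\{\xi\in M\mid\xi\perp BL\}. \]
For an open dense set of $B$, the pairing $\langle\xi,Bu\rangle$ on $M\times L$ has maximal rank, and then
\begin{equation}\label{eq:drop}
\dim L-\dim L'=\dim M-\dim M'=\min(\dim L,\dim M).
\end{equation}
Let $\mathcal L_0$ consist of the spaces $L(S)=\{u\mid\supp\,u\subset S,\ \sum_vu_v=0\}$ for $S\subset V$, and let $\mathcal N_0=\{\R^N\}$.
For $i=0,\dots,n$, choose a linear map $A_i$ satisfying \eqref{eq:drop} for all $(L,M)\in\mathcal L_i\times\mathcal N_i$.
Let $\mathcal L_{i+1}$ and $\mathcal N_{i+1}$ be the finite families of the resulting spaces $L'$ and $M'$.
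We take $A_0$ close to $A$.

For $0<t<1$ put $t_i=t^{1-2^{-i}}$. Then
\begin{equation}\label{eq:t}
t_0=1,\qquad t<t_{i+1}<t_i,\qquad t_{i+1}^2/t_i=t.
\end{equation}
Let $\Lambda=\{a_0^{-1},\dots,a_n^{-1}\}$, and let $\varphi_a$ be the sum of $t_iA_i$ over the indices with $a_i^{-1}=a$.
The norm condition of Theorem \ref{thm:tech} holds for small $t$.

\subsection{Elimination}

Let $z,z'\in Z$ satisfy \eqref{eq:same}, and put $u_g=z_g-z'_g$. Then
\begin{equation}\label{eq:linear}
\sum_{l=0}^nt_lA_lu_{a_l^{-1}h}=0\qquad(\forall h\in\Gamma).
\end{equation}
Put $L^0_g=L(\supp\,z_g\cup\supp\,z'_g)$ and $M^0_g=\R^N$.
Define $(L^{i+1}_g,M^{i+1}_{a_ig})$ as the pair $(L',M')$ obtained from $(L^i_g,M^i_{a_ig})$ and $A_i$.

\begin{lemma}\label{lem:error}
The numbers $\varepsilon_i=\sup_g\dist(u_g,L^i_g)$ satisfy $t_i\varepsilon_i=O(t)$ for $0\le i\le n+1$, with constants independent of $t,z,z'$.
\end{lemma}

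\begin{proof}
We have $\varepsilon_0=0$.
Let $i\le n$, let $h=a_ig$, and pair \eqref{eq:linear} with a unit vector $\xi\in M^i_h$.
For $l<i$ we have $\xi\in M^{l+1}_h$, so $\xi$ is orthogonal to $A_lL^l_{a_l^{-1}h}$.
Hence the $l$-th term is $O(t_l\varepsilon_l)$.
The terms with $l>i$ are $O(t_{i+1})$, because $u$ is bounded. Thus
\[ |\langle\xi,A_iu_g\rangle|=O\Bigl(t_i^{-1}\Bigl(t_{i+1}+\sum_{l<i}t_l\varepsilon_l\Bigr)\Bigr). \]
The seminorm $\dist(u,L)+\max_{\xi\in M,\,|\xi|\le1}|\langle\xi,A_iu\rangle|$ has kernel $L'$, so it bounds $\dist(u,L')$ up to a constant.
Only finitely many pairs $(L,M)$ occur. Therefore
\[ \varepsilon_{i+1}=O\Bigl(t_i^{-1}\Bigl(t_{i+1}+\sum_{l\le i}t_l\varepsilon_l\Bigr)\Bigr). \]
By induction and \eqref{eq:t}, $t_{i+1}\varepsilon_{i+1}=O(t_{i+1}^2/t_i)=O(t)$.
\end{proof}

We have $t/t_{n+1}\to0$ as $t\to0$.
So we can fix $t$, independently of $z$ and $z'$, such that $\varepsilon_{n+1}<1/|V|$.

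Call $g$ \textbf{split} if $z_g$ and $z'_g$ have disjoint supports. We must show that $e$ is not split.
If $g$ is split, then $|u_g|\ge1/|V|$.
Hence $L^{n+1}_g\ne0$, and so $L^i_g\ne0$ for all $i$. Put
\[ s^i(g)=\begin{cases}\dim L^i_g-1&\text{if $g$ is split},\\ \dim L^i_g&\text{otherwise},\end{cases}\qquad r^i(g)=\dim M^i_g. \]
In both cases $s^0(g)\le\kappa(z_g)+\kappa(z'_g)$. So $\omega=(s^0(g))_{g\in\Gamma}$ belongs to $\Omega$.

For split $g$, \eqref{eq:drop} and $L^{i+1}_g\ne0$ imply
\begin{equation}\label{eq:split}
r^i(a_ig)\le s^i(g),\qquad r^{i+1}(a_ig)=0.
\end{equation}
Therefore, for every $g$, step $i$ lowers both $s^i(g)$ and $r^i(a_ig)$ by their minimum.
This is exactly the move $a_i$ of Section \ref{sec:greedy}, evaluated along the orbit of $\omega$.
Proposition \ref{prop:greedy} gives an index $i$ with $r^{n+1}(a_i)>0$.
By \eqref{eq:split}, $e$ is not split.
This completes the proof of Theorem \ref{thm:tech}, and with it that of Theorem \ref{thm:main}.

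\section{Markers and Rokhlin towers}\label{sec:towers}

Here we prove Theorem \ref{thm:URP}.
Let $\Gamma$ be infinite and virtually polycyclic, and let $X$ have the marker property.
Every subgroup of $\Gamma$ is finitely generated.
So the compact space $\mathrm{Sub}(\Gamma)\subset\{0,1\}^\Gamma$ of subgroups is countable.

\subsection{Markers make stabilizers rare}

\begin{lemma}\label{lem:IRS}
For $a\ne e$ and $\eta>0$ there is a finite set $L\subset\Gamma\setminus\{e\}$ with the following property.
Let $\lambda$ be a conjugation-invariant probability measure on $\mathrm{Sub}(\Gamma)$ such that almost every subgroup has a conjugate disjoint from $L$.
Then $\lambda\{H\mid a\in H\}<\eta$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples $\lambda_n$ for finite sets $L_n$ increasing to $\Gamma\setminus\{e\}$.
We may assume $\lambda_n\to\lambda$.
Then $\lambda\{H\mid a\in H\}\ge\eta$, so $\lambda$ has an atom $H_*\ni a$.
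The conjugates of $H_*$ are atoms of equal mass, so there are finitely many of them.
For large $n$, each of them meets $L_n$.

As $H_*$ is finitely generated, the set $\{H\mid H\supset H_*\}$ is clopen.
So it has positive $\lambda_n$-measure for large $n$.
But every conjugate of such an $H$ meets $L_n$, a contradiction.
\end{proof}

\subsection{Colorings with three colors}

Reducing the number of colors for one group element at a time is an idea of Naryshkin \cite{Nar24}.
The staggered thresholds below are a form of the Kolmogorov--Ostrand trick, used in mean dimension theory in \cite{Lev,Mey}.

\begin{lemma}\label{lem:color}
For $a\ne e$ and $\eta>0$ there are a Borel map $c:X\to\{0,1,2\}$ and a closed set $E\subset X$ such that:
\begin{enumerate}
\item $\mu(E)<5\eta$ for all $\mu\in\M(\Gamma)$;
\item on $X\setminus E$, the map $c$ is locally constant and $c(ax)\ne c(x)$.
\end{enumerate}
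\end{lemma}

\begin{proof}
Take $L$ from Lemma \ref{lem:IRS}.
Enlarge it to contain $L_0^{-1}L_0\setminus\{e\}$ for some finite $L_0$ with $|L_0|>1/\eta$.
Let $U$ be given by the marker property for $L$. Then $\mu(U)<\eta$ for all $\mu\in\M(\Gamma)$.
Choose a continuous $h:X\to[0,1]$ with $\{h>0\}=U$.

The stabilizer of $I_h(x)$ is a Borel, equivariant function of $x$, and it is disjoint from $L$ when $x\in U$.
Since $\Gamma U=X$, Lemma \ref{lem:IRS} gives $\mu\{x\mid I_h(ax)=I_h(x)\}<\eta$ for all $\mu\in\M(\Gamma)$.
By upper semicontinuity and the compactness of $\M(\Gamma)$, there are a finite $W\subset\Gamma$ and an integer $q\ge1$ such that the closed set
\[ E_0=\{x\mid|h(gax)-h(gx)|\le2/q\ \text{ for all }g\in W\} \]
satisfies $\mu(E_0)<\eta$ for all $\mu\in\M(\Gamma)$.

Call $v|_W$ the \textit{label} of $v\in\{0,\dots,q\}^\Gamma$, and order the labels linearly.
Define $\Phi(v)\in\{0,1,2\}$ by induction on the label.
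It is the least color not used by those of $av$ and $a^{-1}v$ whose label is smaller than that of $v$.
Then $\Phi$ depends only on the coordinates in a finite set $W'\supset W$, and
\begin{equation}\label{eq:Phi}
v|_W\ne(av)|_W\ \Longrightarrow\ \Phi(v)\ne\Phi(av).
\end{equation}

List $W'\cup W'a$ one coset $g\langle a\rangle$ after another, and within a coset by increasing exponent of $a$.
Assign increasing numbers $\theta_g\in(0,1)$ along this list, and put $\theta_g=1/2$ elsewhere.
For $g\in W'$, let $J_g$ be the closed interval with endpoints $\theta_g$ and $\theta_{ga}$.
These endpoints are consecutive in the list, except for at most one $g$ per coset when $a$ has finite order.
So each point lies in at most three intervals $J_g$. Define
\begin{gather*}
v(x)_g=\lfloor qh(gx)+\theta_g\rfloor,\qquad c(x)=\Phi(v(x)),\\
E_1=\bigcup_{g\in W'}\{x\mid qh(gx)+\theta_g\in\Z\},\\
E_2=\bigcup_{g\in W'}\{x\mid(qh(gax)+J_g)\cap\Z\ne\emptyset\}.
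\end{gather*}
For each $x$, at most one $\theta\in(0,1)$ satisfies $qh(x)+\theta\in\Z$, and none does if $x\notin U$.
By invariance, $\mu(E_1)\le\mu(U)$ and $\mu(E_2)\le3\mu(U)$.
So $E=E_0\cup E_1\cup E_2$ satisfies (1).

The map $c$ is locally constant off $E_1$.
If $x\notin E_2$, then $v(ax)$ and $av(x)$ agree on $W'$, so $c(ax)=\Phi(av(x))$.
If $x\notin E_0$, then $v(x)$ and $av(x)$ have different labels.
Now (2) follows from \eqref{eq:Phi}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:URP}}

Let $\Gamma$ act on $\widetilde\Sigma=\prod_{a\ne e}\{0,1,2\}^\Gamma$ by the shift in each factor. Put
\[ \Sigma=\{y\in\widetilde\Sigma\mid y_{a,ag}\ne y_{a,g}\ \text{ for all }a\ne e,\ g\in\Gamma\}. \]
This is a nonempty zero dimensional system.
It is free, because $ay=y$ would give $y_{a,a}=y_{a,e}$.
So, given $K$ and $\varepsilon$, it has a clopen castle $(S_i,O_i)$ satisfying \eqref{eq:URP}.

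Extend the bases to clopen subsets of $\widetilde\Sigma$.
The set $D$ of points lying in at least two levels is clopen and disjoint from $\Sigma$.
Remove $S_i^{-1}D$ from the $i$-th base.
This gives a clopen castle $(S_i,\widetilde O_i)$ in $\widetilde\Sigma$ with $\widetilde O_i\cap\Sigma=O_i$.

For $a\ne e$ and $n\ge1$, take $c_{a,n}$ and $E_{a,n}$ from Lemma \ref{lem:color} with $\eta=1/n$.
Define an equivariant Borel map
\[ \Psi_n:X\to\widetilde\Sigma,\qquad\Psi_n(x)_{a,g}=c_{a,n}(gx). \]
For any invariant measures $\mu_n$ on $X$, every limit point of $(\Psi_n)_*\mu_n$ is an invariant measure on $\Sigma$.
Hence, for large $n$, the disjoint sets $s\Psi_n^{-1}(\widetilde O_i)$ $(s\in S_i)$ have total measure greater than $1-\varepsilon$ for every invariant measure on $X$.

Each $\widetilde O_i$ depends on finitely many coordinates $(a,g)$.
So $\Psi_n^{-1}(\widetilde O_i)$ differs from its interior only inside a bounded number of sets $g^{-1}E_{a,n}$.
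These have measure $O(1/n)$, uniformly over the invariant measures.
For large $n$, the interiors are therefore the bases of a castle in $X$ satisfying \eqref{eq:URP} with $2\varepsilon$ in place of $\varepsilon$.
This proves Theorem \ref{thm:URP}.

\section{Proof of Theorem \ref{thm:nonamenable}}

As $\Gamma$ is not amenable, there is a $\Gamma$-system $Y$ with no invariant probability measure.
It has at least two points. Let
\[ X=\bigl(Y\times([0,1]^N)^\Gamma\bigr)\sqcup\{*\}, \]
where $*$ is an isolated fixed point.
The only invariant measure is the point mass at $*$, so $\dim(X,\Gamma)=0$.

Define $f_0(y,z)=z_e$ and $f_0(*)=0$.
Let $f\in C(X,[0,1]^N)$ differ from $f_0$ by at most $1/2$ in each coordinate, and put $o=(1/2,\dots,1/2)$.
For each $y\in Y$, the formula
\[ z\longmapsto\bigl(o+z_g-f(gy,gz)\bigr)_{g\in\Gamma} \]
defines a continuous self-map of the compact convex set $([0,1]^N)^\Gamma$.
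By the Schauder--Tychonoff theorem it has a fixed point $z(y)$.
Then $I_f(y,z(y))$ is the constant configuration $o$, whatever $y$ is.
So $I_f$ fails to be injective for every $f$ in a neighborhood of $f_0$.
This proves Theorem \ref{thm:nonamenable}.

\begin{thebibliography}{CJMST}

\bibitem[BCR]{BCR}
J. Bochnak, M. Coste, M-F. Roy, Real algebraic geometry, Springer-Verlag, Berlin, 1998.

\bibitem[CJMST]{CJMST}
C. Conley, S. Jackson, A. Marks, B. Seward, R. Tucker-Drob,
Borel asymptotic dimension and hyperfinite equivalence relations, Duke Math. J. \textbf{172} (2023).

\bibitem[DZ]{DZ}
T. Downarowicz, G. Zhang,
Symbolic extensions of amenable group actions and the comparison property, Mem. Amer. Math. Soc. \textbf{281} (2023).

\bibitem[DL]{DL}
A. Dranishnikov, M. Levin,
A free $\Z$-action by isometries on a compact metric space which is not embeddable into a cubical shift, arXiv:2508.14628.

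\bibitem[GlL]{GlL}
E. Glasner, C. Liu,
Comparison and almost finiteness for actions of amenable groups, arXiv:2609.23702.

\bibitem[GLM]{GLM}
Y. Gutman, M. Levin, T. Meyerovitch,
Equivariant embedding of finite-dimensional dynamical systems, arXiv:2305.17717.

\bibitem[GuL]{GuL}
Y. Gutman, C. Liu,
Generic sharp shift embedding for amenable group actions with the uniform Rokhlin property and comparison, arXiv:2609.31735.

\bibitem[GQT]{GQT}
Y. Gutman, Y. Qiao, M. Tsukamoto,
Application of signal analysis to the embedding problem of $\Z^k$-actions, Geom. Funct. Anal. \textbf{29} (2019) 1440--1502.

\bibitem[GT]{GT}
Y. Gutman, M. Tsukamoto,
Embedding minimal dynamical systems into Hilbert cubes, Invent. Math. \textbf{221} (2020) 113--166.

\bibitem[KS]{KS}
D. Kerr, G. Szab\'o,
Almost finiteness and the small boundary property, Comm. Math. Phys. \textbf{374} (2020) 1--31.

\bibitem[Lev]{Lev}
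M. Levin, Finite-to-one equivariant maps and mean dimension, preprint, 2023.

\bibitem[Lin]{Lin}
E. Lindenstrauss,
Mean dimension, small entropy factors and an embedding theorem, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{89} (1999) 227--262.

\bibitem[LT]{LT}
E. Lindenstrauss, M. Tsukamoto,
Mean dimension and an embedding problem: an example, Israel J. Math. \textbf{199} (2014) 573--584.

\bibitem[LW]{LW}
E. Lindenstrauss, B. Weiss, Mean topological dimension, Israel J. Math. \textbf{115} (2000) 1--24.

\bibitem[Mey]{Mey}
T. Meyerovitch,
A new notion of dimension for dynamical systems and shift embeddability, arXiv:2601.13161.

\bibitem[Nar22]{Nar22}
P. Naryshkin,
Polynomial growth, comparison, and the small boundary property, Adv. Math. \textbf{406} (2022).

\bibitem[Nar24]{Nar24}
P. Naryshkin,
URP, comparison, mean dimension, and sharp shift embeddability, arXiv:2410.01757.

\bibitem[Seg]{Seg}
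D. Segal, Polycyclic groups, Cambridge University Press, Cambridge, 1983.

\bibitem[Shi]{Shi}
R. Shi, A sharp embedding theorem for topological dynamical systems, arXiv:2609.05664.

\bibitem[Tit]{Tit}
J. Tits, Free subgroups in linear groups, J. Algebra \textbf{20} (1972) 250--270.

\end{thebibliography}

\end{document}
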